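\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}

\title{On uniqueness and stability in the inverse problem of isotropic elasticity with many frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract}

We show that the density and both Lam\'e parameters of a smooth isotropic elastic body in $\mathbb R^3$ are determined by the Dirichlet-to-Neumann map on any interval of frequencies, or on a sufficiently long finite time interval. No condition is imposed on the rays or on the ratio of the wave speeds. For media which agree to infinite order on the boundary we also obtain a logarithmic stability estimate. The proofs use the Fourier transform in time, analytic continuation in the frequency, and complex exponential solutions whose large parameter is proportional to the square of the frequency.

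\section{Introduction.}

The inverse problem of elastodynamics asks for the density $\rho$ and the Lam\'e parameters $\lambda,\mu$ of a body, given displacements and tractions on its surface. It is the basic model of seismic imaging, and it also arises in elastography and nondestructive testing. For the scalar wave equation the boundary control method \cite{Be} gives uniqueness without geometric assumptions. That method has not been extended to the recovery of a general elastic medium, where two wave speeds are present. Our aim is to prove uniqueness for all smooth isotropic media.

Rachele recovered the boundary values of $\lambda,\mu,\rho$ and of their derivatives \cite{R1}. Under geometric conditions which exclude caustics she recovered the two speeds \cite{R2} and, with a further restriction on the set where $\lambda=2\mu$, the density \cite{R3}. Stefanov, Uhlmann and Vasy \cite{SUV} found the speeds under a convex foliation condition. The density was treated in that setting in \cite{Bh}, \cite{Z}. All these interior results rest on the propagation of singularities and restrict the geometry of rays. In the static problem, uniqueness of $\lambda,\mu$ was proved for nearly constant $\mu$ in \cite{ER}, \cite{NU}, and for all smooth moduli in the recent preprint \cite{O}. The static problem does not contain $\rho$. After continuation to zero frequency, the theorem of \cite{O} gives $\lambda$ and $\mu$ in Theorem \ref{T1} below, but neither the density nor an estimate. We do not use it.

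Our starting point is the scheme developed for inverse source problems by Cheng, Isakov and Lu \cite{CIL} and by Entekhabi and Isakov \cite{EI}. They link the time harmonic and hyperbolic problems by the Fourier transform in time, and continue the data from an interval of frequencies by estimating harmonic measure. We continue the data to large complex frequencies $k$. There we use solutions of the Sylvester--Uhlmann type \cite{SU}, with exponent $\tau\theta\cdot x$, $\theta\cdot\theta=0$, and we take $k^2$ \emph{of the same order as} $\tau$. This choice is the new point: it puts both wave speeds into the leading transport equations. We then compare the transport equations of two media by Liouville's theorem in $\theta$. That device is due to Eskin \cite{E}, and it was applied to static elasticity by Eskin and Ralston \cite{ER}.

Section 2 reduces uniqueness to the stability estimate. Section 3 contains the continuation of the data and the construction of special solutions. In section 4 we compare the two media and prove the estimate.

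Let $\Omega\subset\mathbb R^3$ be a bounded domain with $C^\infty$ boundary and outer unit normal $\nu$. A \emph{medium} is a triple of real functions $\lambda,\mu,\rho\in C^\infty(\bar\Omega)$ with $\rho>0$, $\mu>0$, $3\lambda+2\mu>0$ on $\bar\Omega$. Put
\[
Lu=\nabla(\lambda\dv u)+\dv\big(\mu(\nabla u+\nabla u^T)\big).
\]
For $z=k^2$ outside the discrete set $\Sigma\subset(0,\infty)$ of Dirichlet eigenvalues, the problem
\begin{equation}\label{PDE}
(L+z\rho)u=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega
\end{equation}
has a unique solution. Its traction is $\Lambda(z)f=\lambda(\dv u)\nu+\mu(\nabla u+\nabla u^T)\nu$. The operator $\Lambda(z):H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ is holomorphic on $\mathbb C\setminus\Sigma$, with simple poles. In the same way, $\Lambda^T$ maps $f\in C_0^\infty(\partial\Omega\times(0,T))$ to the traction on $\partial\Omega\times(0,T)$ of the solution to
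\begin{equation}\label{wave}
\rho\,\partial_t^2U=LU\ \text{ in }\Omega\times(0,T),\quad U=f\ \text{ on }\partial\Omega\times(0,T),\quad U=\partial_tU=0\ \text{ at }t=0.
\end{equation}
Let $T^*$ be the largest distance from a point of $\Omega$ to $\partial\Omega$ in the shear wave metric $(\rho/\mu)|dx|^2$. We fix $0\le K_*<K$ and label the objects attached to two media by $j=1,2$.

Our main results are the following two theorems.

\begin{theorem}\label{T1}
Assume one of the following:

(a) $\Lambda_1(k^2)=\Lambda_2(k^2)$ for all $k\in(K_*,K)$ with $k^2\notin\Sigma_1\cup\Sigma_2$;

(b) $\Lambda_1^T=\Lambda_2^T$ for some $T>2\max(T_1^*,T_2^*)$.

\noindent Then $\lambda_1=\lambda_2$, $\mu_1=\mu_2$ and $\rho_1=\rho_2$ in $\Omega$.
\end{theorem}

\begin{theorem}\label{T2}
Let $M=(M_0,M_1,\dots)$ be a sequence of positive numbers. Assume that the coefficients of both media are bounded by $M_l$ in $C^l(\bar\Omega)$ for every $l$, that $\rho_j,\mu_j,3\lambda_j+2\mu_j\ge1/M_0$, and that the two media agree to infinite order on $\partial\Omega$. Let
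\begin{equation}\label{eps}
\epsilon=\int_{K_*}^K\min\big(1,\|\Lambda_1(k^2)-\Lambda_2(k^2)\|\big)\,dk<1,\qquad E=-\ln\epsilon\in(0,+\infty].
\end{equation}
Then there are an absolute constant $\gamma>0$ and $C=C(\Omega,M,K_*,K)$ such that
\begin{equation}\label{stab}
|\lambda_1-\lambda_2|+|\mu_1-\mu_2|+|\rho_1-\rho_2|\le CE^{-\gamma}\quad\text{in }\Omega.
\end{equation}
\end{theorem}

Both theorems allow caustics, trapped rays, and points where $\lambda=2\mu$. The minimum in \eqref{eps} makes the eigenvalues in the band harmless.

Below, $C$ and $c$ are positive constants depending on $\Omega,M,K_*,K$, and $\gamma$ is an absolute positive constant. All three may change from line to line. We write $\|\cdot\|_{(l)}(B)$ for the norm in $H^l(B)$, and omit $B$ when it is $\mathbb R^3$. The ball $\{|x|<r\}$ is $B_r$. The product $\theta\cdot\xi$ of complex vectors is bilinear.

\section{Uniqueness of identification of the medium}

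We derive Theorem \ref{T1} from Theorem \ref{T2} and two known results.

The first is due to Belishev and Lasiecka \cite{BL}: if $T>2T^*$, then $\Lambda^T$ determines $\Lambda^{T'}$ for every $T'>0$. The second is due to Rachele \cite{R1}, see also \cite{HNZ}: if $\Lambda_1^T=\Lambda_2^T$, then $\lambda,\mu,\rho$ of the two media agree on $\partial\Omega$ together with all derivatives.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $f\in C_0^\infty(\partial\Omega\times(0,\infty))$ and let $U$ solve \eqref{wave} with $T=\infty$. By conservation of energy, applied to $U$ and its time derivatives, every Sobolev norm of $U(\cdot,t)$ is bounded in $t$. So for $\im k>0$ the function
\[
\hat U(x,k)=\int_0^\infty U(x,t)e^{ikt}\,dt
\]
solves \eqref{PDE} with $z=k^2$ and boundary data $\hat f(\cdot,k)$. Hence
\[
\widehat{\Lambda^\infty f}(\cdot,k)=\Lambda(k^2)\hat f(\cdot,k).
\]
It follows that $\Lambda_1^\infty=\Lambda_2^\infty$ if and only if $\Lambda_1(z)=\Lambda_2(z)$ on the connected set $\mathbb C\setminus(\Sigma_1\cup\Sigma_2)$.

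In case (a) the second equality holds by analyticity. In case (b) the first holds by \cite{BL}. So both hold in either case. By \cite{R1} the media agree to infinite order on $\partial\Omega$. Theorem \ref{T2} therefore applies, with a suitable $M$ and with $\epsilon=0$.
\end{proof}

In case (a) the same proof works for any infinite set of frequencies with a finite limit point.

\section{Continuation to complex frequencies and special solutions}

From now on the assumptions of Theorem \ref{T2} are in force. After a dilation, $\bar\Omega\subset B_1$. We extend the first medium to $\mathbb R^3$, keeping its bounds with other constants, and we extend the second medium by the same values. Both extensions are smooth. A family of functions is \emph{bounded in $C^\infty$} if each of its derivatives is bounded by some $C$ on the balls in use.

By Korn's inequality and the spectral theorem, the Dirichlet problem in $\Omega$ or in a ball satisfies
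\begin{equation}\label{res}
\|(L+z\rho)^{-1}\|_{H^{-1}\to H^1_0}\le C\Big(1+\frac{|z|}{d(z)}\Big),
\end{equation}
where $d(z)$ is the distance from $z$ to its spectrum. Consequently $\|\Lambda(z)\|\le C(1+|z|)^2(1+|z|/d(z))$.

\begin{lemma}\label{Lcont}
If $|\im z|\ge2$, then $\|\Lambda_1(z)-\Lambda_2(z)\|\le C|z|^3\epsilon^{c/|z|^2}$.
\end{lemma}

\begin{proof}
Since the coefficients are real, we can take $\im z\ge2$. By the bound for $\Lambda$ we can assume that $\epsilon$ is small. Let $F(z)=\langle(\Lambda_1(z)-\Lambda_2(z))f,f'\rangle$, where $f,f'$ have unit norm in $H^{1/2}$. By Chebyshev's inequality, $|F|\le\sqrt\epsilon$ on a set $\mathcal E\subset(K_*^2,K^2)$ of measure at least $c$.

Put $R=K^2+2$. Let $\Pi(z)$ be the product of $z-z'$ over the points $z'<2R$ of $\Sigma_1\cup\Sigma_2$. By the min-max principle there are at most $C$ factors. Then $\Pi F$ is holomorphic and bounded by $C$ for $|z|\le R$. On the segment $I=[i,1+i]$ we have $|\Pi|\ge1$, and the harmonic measure of $\mathcal E$ in the upper half of the disk $|z|<R$ is at least $c$. The two constants theorem gives $|F|\le C\epsilon^c$ on $I$.

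Finally, $F(z)/(z+i)^3$ is bounded by $C$ in the half plane $\im z>1$. The harmonic measure of $I$ in this half plane is at least $c/|z|^2$ when $\im z\ge2$. A second use of the two constants theorem completes the proof.
\end{proof}

For the rest of this section we fix
\begin{equation}\label{par}
\theta\in\mathbb C^3,\quad\theta\cdot\theta=0,\quad|\theta|=1,\qquad\sigma\in\mathbb C,\quad|\sigma|\le1,\qquad z=\sigma\tau\pm2i,
\end{equation}
where $\tau$ is large and the sign is chosen so that $|\im z|\ge2$. We write $D=\theta\cdot\nabla$. All constants are independent of $\theta,\sigma,\tau$.

We will meet systems of the form
\begin{equation}\label{P}
P=\Delta+\sum_{i=1}^3A_i\partial_i+A_0+zA_*
\end{equation}
with matrix coefficients bounded in $C^\infty$. For them
\begin{equation}\label{Ptau}
P_\tau:=e^{-\tau\theta\cdot x}Pe^{\tau\theta\cdot x}=\tau\mathcal T+P^0,\qquad\mathcal T=2D+\sum\theta_iA_i+\sigma A_*,
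\end{equation}
where $P^0=\Delta+\sum A_i\partial_i+A_0\pm2iA_*$. We call $\mathcal TW=0$ the \emph{transport equation} of $P$. The next lemma uses a convexified weight, as in \cite{DKSU}.

\begin{lemma}\label{Lcar}
Let $B'\Subset B$ be fixed balls and $\tau\ge C$. Then
\begin{gather}
\tau\|W\|_{(0)}\le C\|P_\tau W\|_{(0)},\quad W\in C_0^\infty(B),\label{car}\\
\|\nabla W\|_{(0)}(B')\le C\big(\tau\|W\|_{(0)}(B)+\tau^{-1}\|P_\tau W\|_{(0)}(B)\big),\quad W\in C^\infty(B).\label{cac}
\end{gather}
For each $F\in L^2(B)$ the equation $P_\tau W=F$ has a solution in $B$ with $\tau\|W\|_{(0)}(B)\le C\|F\|_{(0)}(B)$.
\end{lemma}

\begin{proof}
After a rotation, $|e^{-\tau\theta\cdot x}|=e^{\tau_1x_1}$ with $\tau_1=\tau/\sqrt2$. Let $\psi=\tau_1x_1+\omega x_1^2/2$, $\omega\ge1$. Take $\tau$ so large that $\tau_1/2\le\psi'\le2\tau_1$ in $B$ and $\omega\le\tau_1^2$. Then $e^\psi\Delta e^{-\psi}=S+A$, where $S=\Delta+\psi'^2$ is symmetric, $A=-2\psi'\partial_1-\omega$ is antisymmetric, and $[S,A]=4\omega(\psi'^2-\partial_1^2)$. So, for $V\in C_0^\infty(B)$ and in $L^2$ norms,
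\[
\|(S+A)V\|^2\ge\|SV\|^2+\omega\tau_1^2\|V\|^2,\qquad\|\nabla V\|^2\le\|SV\|\|V\|+4\tau_1^2\|V\|^2.
\]
Hence $\omega(\tau_1^2\|V\|^2+\|\nabla V\|^2)\le6\|(S+A)V\|^2$. Since $|z|\le2\tau$, the other terms of $e^\psi Pe^{-\psi}V$ are bounded by $C(\tau\|V\|+\|\nabla V\|)$, with $C$ independent of $\omega$. We absorb them by fixing $\omega$ large. The factor $e^{\omega x_1^2/2}$ is then bounded above and below, and \eqref{car} follows.

To get \eqref{cac}, multiply $P_\tau W$ by $\chi^2\bar W$, with a cut off function $\chi$, and integrate by parts. The last claim follows from the Hahn--Banach theorem and \eqref{car} for the adjoint of $P_\tau$, which has the same form with $-\bar\theta$ in place of $\theta$.
\end{proof}

The operator $D$ is a Cauchy--Riemann operator in the planes parallel to $\operatorname{Re}\theta$ and $\im\theta$. We use the following known fact (\cite{E}, \cite{ER}): for any smooth square matrix $N$ on $\mathbb R^3$ and any ball $B$ there is an invertible matrix $Y\in C^\infty(\bar B)$ with $DY=NY$.

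\begin{lemma}\label{Ltr}
Let the matrix $N$ be bounded in $C^\infty$, and let $l\ge0$ be a fixed integer.

(a) $\|V\|_{(l)}\le C\|(D-N)V\|_{(l)}$ for all $V\in C_0^\infty(B_4)$.

(b) Let $F,V\in C_0^\infty(B_2)$, where $F$ is bounded in $C^\infty$, $\|V\|_{(0)}\le C$, and $\|(D-N)V-F\|_{(-2)}\le\delta$ with small $\delta$. Then there is $V^\sharp\in C_0^\infty(B_3)$ with $\|V^\sharp\|_{(l)}\le C$ and $\|(D-N)V^\sharp-F\|_{(0)}\le C\delta^{3^{-l-1}}$.

(c) The matrix $Y$ above can be chosen with $Y$ and $Y^{-1}$ bounded in $C^\infty$. If $F$ is bounded in $C^\infty$ on a larger ball, then $(D-N)V=F$ has a solution in $B$ which is bounded in $C^\infty$.
\end{lemma}

\begin{proof}
(a) Let $\psi=\omega|x|^2/2$ and $Q=e^\psi De^{-\psi}$. Then $[Q^*,Q]=2\omega$, so $\|QV\|_{(0)}^2\ge2\omega\|V\|_{(0)}^2$. For large $\omega$ this absorbs $N$ and gives the case $l=0$. The general case follows by differentiation and induction.

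(b) Suppose that $\|V\|_{(i)}\le C$ and $\|(D-N)V-F\|_{(i-2)}\le\delta$. Let $J$ be a mollifier of radius $\delta^{1/3}$. Then
\[
(D-N)JV-F=J\big((D-N)V-F\big)+[J,N]V+(JF-F).
\]
The commutator has norm at most $C\delta^{1/3}$ on $H^i$, and at most $C$ from $H^i$ to $H^{i+1}$. So the right side is $O(\delta^{1/3})$ in $H^i$ and $O(1)$ in $H^{i+1}$. By (a), $\|JV\|_{(i+1)}\le C$. Thus $JV$ satisfies the same assumptions with $i+1$ and $C\delta^{1/3}$. We apply this step $l+1$ times, starting with $i=0$.

(c) After a rotation, $\theta=(1,i,0)/\sqrt2$. Let $\mathcal K$ be the Cauchy transform in $x_1+ix_2$, normalized by $D\mathcal K=I$. Let $\chi=1$ on $B$ be a cut off function. If $DY_0=N_0Y_0$ near the support of $\chi$ and $N$ is uniformly close to $N_0$, we take $Y=Y_0(I+Z)$, where
\[
Z=\mathcal K\big(\chi Y_0^{-1}(N-N_0)Y_0(I+Z)\big).
\]
This equation has a uniformly small solution, given by the Neumann series. Differentiating it bounds all derivatives of $Z$. Bounded sets of $C^\infty$ are precompact, so finitely many $N_0$ suffice. For the last claim construct $Y$ on the larger ball and take $V=Y\mathcal K(\chi Y^{-1}F)$.
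\end{proof}

We now return to elasticity. As in the theory of unique continuation (see \cite{EINT}), we add the unknown $p=\dv u$. If $(L+z\rho)u=0$, then
\begin{equation}\label{up}
\begin{aligned}
&\mu\Delta u+(\lambda+\mu)\nabla p+p\nabla\lambda+(\nabla u+\nabla u^T)\nabla\mu+z\rho u=0,\\
&(\lambda+2\mu)\Delta p+2\nabla\mu\cdot\Delta u+2\nabla(\lambda+\mu)\cdot\nabla p+p\Delta\lambda+2\sum_{i,l}\partial_i\partial_l\mu\,\partial_iu_l+z(\rho p+\nabla\rho\cdot u)=0.
\end{aligned}
\end{equation}
The second equation is the divergence of the first. The matrix in front of $\Delta(u,p)$ is triangular and invertible, so \eqref{up} is equivalent to a system \eqref{P}. For the $j$-th medium we call it $P_j$, and we call its transport operator $\mathcal T_j$. The transport equation for an amplitude $(a,b)\in\mathbb C^3\times\mathbb C$ is equivalent to
\begin{gather}
2\mu Da+(D\mu+\sigma\rho)a+\big(\nabla\mu\cdot a+(\lambda+\mu)b\big)\theta=0,\label{ta}\\
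2(\lambda+2\mu)Db+2bD(\lambda+\mu)+4\nabla\mu\cdot Da+2a\cdot D\nabla\mu+\sigma(\rho b+\nabla\rho\cdot a)=0.\label{tb}
\end{gather}

Introduce
\[
s=\frac\rho\mu,\qquad q=\frac{\rho}{\lambda+2\mu},\qquad\kappa=\frac1\mu,\qquad m=\frac1\mu+\frac1{\lambda+\mu}.
\]
Here $s$ and $q$ are the squared slownesses of the shear and pressure waves, and $s-q\ge c$. For amplitudes with $a=\varphi\theta$ we put
\begin{equation}\label{ab}
\alpha=\mu\varphi,\qquad\beta=(\lambda+2\mu)b/\mu.
\end{equation}
Then \eqref{ta} becomes $2D\alpha+\sigma s\alpha+\beta/m=0$, and \eqref{tb} becomes
\[
2D(\mu\beta)-2bD\mu+4D\mu\,D\varphi+2\varphi D^2\mu+\sigma(\rho b+\varphi D\rho)=0.
\]
Substitute $D\varphi=\kappa D\alpha+\alpha D\kappa$, eliminate $D\alpha$, and divide by $\mu$. Using $D^2\kappa=2\kappa^3(D\mu)^2-\kappa^2D^2\mu$, we arrive at
\begin{equation}\label{N}
D\begin{pmatrix}\alpha\\\beta\end{pmatrix}=N\begin{pmatrix}\alpha\\\beta\end{pmatrix},\qquad
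N=-\frac12\begin{pmatrix}\sigma s&1/m\\\sigma D(s\kappa)-2D^2\kappa&\sigma q\end{pmatrix}.
\end{equation}
We write $N_j$ for this matrix for the $j$-th medium.

\begin{lemma}\label{Lcgo}
There is a $2\times2$ matrix $Y_1$ on $B_5$ such that $DY_1=N_1Y_1$, the matrices $Y_1,Y_1^{-1}$ are bounded in $C^\infty$, and the following holds. Let $W_0=(\varphi\theta,b)$ correspond by \eqref{ab} to a column of $Y_1$. For $\tau\ge C$ there is a smooth solution $u_1$ of $(L_1+z\rho_1)u_1=0$ in $B_5$ for which $W_1=e^{-\tau\theta\cdot x}(u_1,\dv u_1)$ satisfies
\begin{equation}\label{W1}
\|W_1-W_0\|_{(0)}(B_5)\le C\tau^{-1},\qquad\|\nabla W_1\|_{(0)}(B_4)\le C\tau.
\end{equation}
\end{lemma}

\begin{proof}
We omit the index of the medium and use a variant of the representation by potentials in \cite{ER}. Direct differentiation shows that $(L+z\rho)(X+\nabla\Phi)=\mathcal F+\nabla\mathcal F_0$, where
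\begin{align*}
\mathcal F&=\mu\Delta X-2\Delta\Phi\,\nabla\mu-(\dv X)\nabla\mu+(\nabla X+\nabla X^T)\nabla\mu-2(\nabla^2\mu)\nabla\Phi+z(\rho X-\Phi\nabla\rho),\\
\mathcal F_0&=(\lambda+2\mu)\Delta\Phi+2\nabla\mu\cdot\nabla\Phi+(\lambda+\mu)\dv X+z\rho\Phi.
\end{align*}
The system $\mathcal F=0$, $\mathcal F_0=0$ is again equivalent to one of the form \eqref{P}. With $w=\theta\cdot v$, its transport equation for an amplitude $(v,\varphi)$ is
\begin{gather}
2\mu Dv+(D\mu+\sigma\rho)v+(\nabla\mu\cdot v)\theta=(w+4D\varphi)\nabla\mu+(2D\nabla\mu+\sigma\nabla\rho)\varphi,\label{tv}\\
2(\lambda+2\mu)D\varphi+(2D\mu+\sigma\rho)\varphi+(\lambda+\mu)w=0.\label{tf}
\end{gather}
The product of \eqref{tv} with $\theta$ is
\begin{equation}\label{tw}
2\mu Dw+\sigma\rho w=4D\mu\,D\varphi+(2D^2\mu+\sigma D\rho)\varphi.
\end{equation}
So \eqref{tf}, \eqref{tw} is a closed $2\times2$ system for $(\varphi,w)$. By Lemma \ref{Ltr}(c) it has an invertible matrix solution on $B_7$.

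For each column we seek $v=w\bar\theta+v'$ with $\theta\cdot v'=0$. The left side of \eqref{tv} preserves the condition $\theta\cdot v'=0$. By \eqref{tw}, the resulting source term satisfies this condition too. Thus \eqref{tv} is an inhomogeneous $2\times2$ system for $v'$, which we solve on $B_6$ by Lemma \ref{Ltr}(c).

By \eqref{Ptau} and Lemma \ref{Lcar}, the system $\mathcal F=0$, $\mathcal F_0=0$ has a solution
\[
(X,\Phi)=e^{\tau\theta\cdot x}\big((v,\varphi)+r\big),\qquad\tau\|r\|_{(0)}(B_5)+\|\nabla r\|_{(0)}(B_5)\le C.
\]
It is smooth by ellipticity. Put $u_1=\tau^{-1}(X+\nabla\Phi)$. Since $\mathcal F_0=0$,
\[
(\lambda+2\mu)\tau\dv u_1=\mu\dv X-2\nabla\mu\cdot\nabla\Phi-z\rho\Phi.
\]
This gives the first bound in \eqref{W1}, with $(\lambda+2\mu)b=\mu w-(2D\mu+\sigma\rho)\varphi$. The second bound follows from \eqref{cac}, because $P_{1,\tau}W_1=0$.

Letting $\tau\to\infty$ in $\mathcal T_1W_1=-\tau^{-1}P_1^0W_1$, we get $\mathcal T_1W_0=0$, which is \eqref{N}. Finally, the map
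\[
(\varphi,w)\mapsto(\alpha,\beta)=\big(\mu\varphi,\;w-\kappa(2D\mu+\sigma\rho)\varphi\big)
\]
is invertible at every point. So the two columns form the required matrix $Y_1$.
\end{proof}

\section{Stability for the inverse problem of elasticity}

Let $C_0$ be a large constant, to be fixed in the proof of Lemma \ref{Lgauge}. In the next two lemmas we assume that $\tau\ge C$ and
\begin{equation}\label{H}
\|\Lambda_1(z)-\Lambda_2(z)\|\le e^{-C_0\tau}\quad\text{when }|\im z|\ge2,\ |z|\le2\tau.
\end{equation}
We call a function \emph{small} if its norm in $L^2(B_4)$ is at most $C\tau^{-\gamma}$. By interpolation, a small function which is bounded in $H^l(B_4)$ is also $O(\tau^{-\gamma})$ in $H^{l-1}(B_4)$, with a smaller $\gamma$. For $2\times2$ matrices $G$ we put
\[
\mathcal PG=DG-N_2G+GN_1.
\]

\begin{lemma}\label{Lgauge}
For all $\theta,\sigma$ in \eqref{par} there is a smooth matrix $G$ such that $G=I$ outside $B_3$, $\|G\|_{(8)}(B_4)\le C$, and $\mathcal PG$ is small.
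\end{lemma}

\begin{proof}
Take a column of $Y_1$ and the corresponding $W_0,u_1,W_1$. By \eqref{W1}, $\|u_1\|_{(1)}(B_4)\le e^{C\tau}$. Let $\tilde u$ be equal to $u_1$ outside $\Omega$, and let it solve \eqref{PDE} for the second medium in $\Omega$, with $f=u_1|_{\partial\Omega}$. The media coincide outside $\Omega$. So $(L_2+z\rho_2)\tilde u$ is a layer on $\partial\Omega$ with density $(\Lambda_1(z)-\Lambda_2(z))f$. Its norm in $H^{-1}(B_4)$ is at most $e^{(C-C_0)\tau}$.

Removing this layer by \eqref{res}, we get a smooth solution $u_2$ of $(L_2+z\rho_2)u_2=0$ in $B_4$ with
\[
\|u_2-u_1\|_{(1)}(B_4\setminus\bar\Omega)\le e^{(C-C_0)\tau}.
\]
By interior elliptic estimates, a bound of the same form holds in $H^2(B_2\setminus\bar B_1)$.

Put $W_2=e^{-\tau\theta\cdot x}(u_2,\dv u_2)$ and $V=\chi(W_2-W_1)$, where $\chi\in C_0^\infty(B_2)$ and $\chi=1$ on $B_1$. Then
\begin{equation}\label{PV}
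P_{2,\tau}V=(P_{1,\tau}-P_{2,\tau})W_1+[P_{2,\tau},\chi](W_2-W_1).
\end{equation}
We fix $C_0$ so large that the last term is $O(1)$ in $L^2$. The operator $P_1-P_2$ has order one, and its coefficients vanish outside $\Omega$. So the first term on the right is $O(\tau)$ by \eqref{W1}, and \eqref{car} gives $\|V\|_{(0)}\le C$. Dividing \eqref{PV} by $\tau$ and using \eqref{Ptau}, \eqref{W1}, we obtain
\[
\|\mathcal T_2V-(\mathcal T_1-\mathcal T_2)W_0\|_{(-2)}\le C\tau^{-1}.
\]
By Lemma \ref{Ltr}(b) and $\mathcal T_1W_0=0$, there is $V^\sharp=(a^\sharp,b^\sharp)\in C_0^\infty(B_3)$, bounded in $H^8$, such that $\mathcal T_2(W_0+V^\sharp)$ is small.

The vector part of $W_0$ is parallel to $\theta$. So the cross product of \eqref{ta} with $\theta$ shows that
\[
2\mu_2D(\theta\times a^\sharp)+(D\mu_2+\sigma\rho_2)\,\theta\times a^\sharp
\]
is small. By Lemma \ref{Ltr}(a), $\theta\times a^\sharp$ is small, and by interpolation so are its first derivatives. Since $a^\sharp=(\bar\theta\cdot a^\sharp)\theta-\bar\theta\times(\theta\times a^\sharp)$, we may replace $a^\sharp$ by $(\bar\theta\cdot a^\sharp)\theta$.

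Now apply the substitution \eqref{ab} of the second medium to $W_0+V^\sharp$, and do this for both columns. We obtain a matrix $Y_2$, bounded in $H^8(B_4)$ and equal to $Y_1$ outside $B_3$, for which $DY_2-N_2Y_2$ is small. The matrix $G=Y_2Y_1^{-1}$ has the required properties.
\end{proof}

Next we let $\theta$ run over the conic
\[
\theta(\zeta)=(1-\zeta^2,\;i(1+\zeta^2),\;2\zeta),\qquad\zeta\in\mathbb C,\qquad|\theta(\zeta)|=\sqrt2\,(1+|\zeta|^2).
\]
Fix $\eta\in\mathbb R^3$ with $|\eta|\le1$. Let $\mathcal P_\zeta$ be the operator $\mathcal P$ formed with $\theta=\theta(\zeta)$ and $\sigma=\eta\cdot\theta(\zeta)$. It is a polynomial in $\zeta$. We denote matrix entries by superscripts.

\begin{lemma}\label{Lliou}
There are functions $g,h$ equal to $1$ outside $B_3$, and matrices $G(\zeta)$, $|\zeta|\le1$, all bounded in $H^8(B_4)$, such that
\[
\mathcal P_\zeta G(\zeta),\qquad G^{12}(\zeta),\qquad G^{11}(\zeta)-g,\qquad G^{22}(\zeta)-h
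\]
are small. The functions $g,h$ do not depend on $\zeta$.
\end{lemma}

\begin{proof}
Let $\delta=C\tau^{-\gamma}$ bound $\|\mathcal PG\|_{(1)}(B_4)$ in Lemma \ref{Lgauge}. For $r>0$ put $J_r=\operatorname{diag}(1,r)$. By \eqref{N},
\[
N_j(r\theta,r\sigma)=rJ_rN_j(\theta,\sigma)J_r^{-1}.
\]
So we define $G(\zeta)=J_rGJ_r^{-1}$, where $r=|\theta(\zeta)|$ and $G$ is given by Lemma \ref{Lgauge} for $\theta(\zeta)/r$ and $\eta\cdot\theta(\zeta)/r$. To have a measurable function, we do this on a square lattice of mesh $\delta$ and extend $G(\zeta)$ as a constant to each cell. In $H^8(B_4)$ we then have
\begin{equation}\label{growth}
G^{11},\,G^{22}=O(1),\qquad G^{12}=O\big((1+|\zeta|)^{-2}\big),\qquad G^{21}=O\big((1+|\zeta|)^{2}\big).
\end{equation}

Let $R\ge2$ and $|\zeta|,|\zeta'|\le2R$. In the rest of the proof, $O_R$ denotes a bound with a constant $CR^n$, for an absolute integer $n$. By the scaling above, $\mathcal P_\zeta G(\zeta)=O_R(\delta)$ in $H^1$, and Lemma \ref{Ltr}(a) holds for $\mathcal P_\zeta$ with the constant $O_R(1)$. We have
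\begin{equation}\label{diff}
\mathcal P_\zeta G(\zeta')=(\mathcal P_\zeta-\mathcal P_{\zeta'})G(\zeta')+O_R(\delta)\quad\text{in }H^1.
\end{equation}
The difference $G(\zeta')-G(\zeta)$ vanishes outside $B_3$. So Lemma \ref{Ltr}(a) shows that it is $O_R(|\zeta'-\zeta|+\delta)$ in $H^1$. Inserting this into \eqref{diff}, we get
\begin{equation}\label{aff}
\mathcal P_\zeta G(\zeta')=(\zeta-\zeta')(\partial_\zeta\mathcal P_\zeta)G(\zeta)+O_R(\delta)\quad\text{in }L^2,\ \text{ when }|\zeta'-\zeta|\le\sqrt\delta.
\end{equation}

Let $\tilde G=\phi*G$, where $\phi$ is a mollifier in $\zeta$ of radius $\sqrt\delta$. The function $\bar\partial\phi$ annihilates $1$ and $\zeta$, and its $L^1$ norm is $O(\delta^{-1/2})$. Hence $\bar\partial\tilde G$ vanishes outside $B_3$, and \eqref{aff} gives $\mathcal P_\zeta\bar\partial\tilde G(\zeta)=O_R(\sqrt\delta)$. Using Lemma \ref{Ltr}(a) again, we obtain
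\[
\bar\partial\tilde G=O_R(\sqrt\delta),\qquad\tilde G-G=O_R(\sqrt\delta)\qquad\text{in }L^2(B_4),\ \text{ for }|\zeta|\le R.
\]

Apply the Cauchy--Pompeiu formula to $\tilde G$ in the disk $|\zeta|<R$, and use \eqref{growth} on its boundary. For $|\zeta|\le1$ it shows that $G^{12}(\zeta)$, $G^{11}(\zeta)-G^{11}(0)$ and $G^{22}(\zeta)-G^{22}(0)$ have $L^2$ norms at most $C(R^{-1}+R^{n+1}\sqrt\delta)$. It remains to take $R=\delta^{-1/(2n+4)}$, $g=G^{11}(0)$ and $h=G^{22}(0)$.
\end{proof}

We can now prove the stability estimate.

\begin{proof}[Proof of Theorem \ref{T2}]
We can assume that $E$ is large. By Lemma \ref{Lcont}, condition \eqref{H} holds for $\tau=cE^{1/3}$. If $\epsilon=0$, it holds for every $\tau$. So it suffices to show that \eqref{H} implies that the coefficients differ by $O(\tau^{-\gamma})$.

We write $X\approx X'$ if $|X-X'|\le C\tau^{-\gamma}$ in $B_4$. All expressions below are bounded in $H^7(B_4)$. By interpolation, smallness in $L^2$ therefore implies $\approx0$, and relations $\approx$ can be differentiated.

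By Lemma \ref{Lliou} and \eqref{N}, for $|\zeta|\le1$ the four entries of $\mathcal P_\zeta G\approx0$ read
\begin{gather}
h/m_2\approx g/m_1,\label{e12}\\
2Dg+\sigma(s_2-s_1)g+G^{21}/m_2\approx0,\label{e11}\\
2Dh+\sigma(q_2-q_1)h-G^{21}/m_1\approx0,\label{e22}\\
2DG^{21}+\sigma(q_2-s_1)G^{21}+\big(\sigma D(s_2\kappa_2)-2D^2\kappa_2\big)g-\big(\sigma D(s_1\kappa_1)-2D^2\kappa_1\big)h\approx0.\label{e21}
\end{gather}

Multiply \eqref{e11} by $h$ and \eqref{e22} by $g$, and add. By \eqref{e12} the terms with $G^{21}$ cancel. Since $\sigma=\eta\cdot\theta$, and the vectors $\theta(0),\theta(1),\theta(-1)$ span $\mathbb C^3$, we get
\[
2\nabla(gh)+\eta\,(s_2+q_2-s_1-q_1)\,gh\approx0.
\]
Integrating along lines orthogonal to $\eta$, which start outside $B_3$, we find $gh\approx1$. The choice $\eta=(1,0,0)$ then gives
\begin{equation}\label{sum}
s_1+q_1\approx s_2+q_2.
\end{equation}
By \eqref{e12}, $g^2\approx m_1/m_2$. The function $g$ is continuous and equals $1$ outside $B_3$. Hence, for every $\eta$,
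\[
g\approx g_0:=(m_1/m_2)^{1/2},\qquad h\approx1/g_0,\qquad G^{21}\approx-m_2\big(2Dg_0+\sigma(s_2-s_1)g_0\big).
\]

Now take $\zeta=0$, so that $D=\partial_1+i\partial_2$ and $\sigma=\eta_1+i\eta_2$. After the last three relations are inserted, the left side of \eqref{e21} is a quadratic polynomial in $\sigma$ whose coefficients do not depend on $\eta$. Taking $\sigma=0,1,-1$, we see that each coefficient is $\approx0$. The coefficients of $\sigma^2$ and $\sigma^0$ give
\begin{gather}
(s_1-q_2)(s_2-s_1)\approx0,\label{c2}\\
2D(m_2Dg_0)+g_0D^2\kappa_2-g_0^{-1}D^2\kappa_1\approx0.\label{c0}
\end{gather}
Relation \eqref{c0} corresponds to the static identity of \cite{ER}. Relations \eqref{sum} and \eqref{c2} are the information gained from the frequency.

By \eqref{sum}, $2(s_1-q_2)\approx(s_1-q_1)+(s_2-q_2)\ge c$. So \eqref{c2} and \eqref{sum} yield
\begin{equation}\label{speeds}
s_1\approx s_2,\qquad q_1\approx q_2.
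\end{equation}
Since $m/\kappa=s/(s-q)$, it follows that $\kappa_1\approx g_0^2\kappa_2$. We insert this into \eqref{c0} and use $m_2-\kappa_2=1/(\lambda_2+\mu_2)$. The result is
\[
\frac{D^2g_0}{\lambda_2+\mu_2}+\Big(Dm_2-2D\kappa_2-\kappa_2\frac{Dg_0}{g_0}\Big)Dg_0\approx0.
\]
We regard this as a linear first order equation for $Dg_0\in C_0^\infty(B_4)$, with coefficients bounded in $C^\infty$. Lemma \ref{Ltr}(a) gives $Dg_0\approx0$. Applied once more, to $g_0-1$, it gives $g_0\approx1$. Thus $\mu_1\approx\mu_2$. Finally, $\rho=s\mu$ and $\lambda=\rho/q-2\mu$, so \eqref{speeds} completes the proof of \eqref{stab}.
\end{proof}

\section{Conclusion}

We made no attempt to optimize the exponent $\gamma$, or to count the derivatives which the proof needs. It would be useful to remove the assumption on the boundary values from Theorem \ref{T2}. This calls for a stable version of the boundary determination in \cite{R1} from a band of frequencies. An estimate in terms of $\Lambda^T$ for finite $T$ would also need a quantitative form of the continuation in \cite{BL}. We have not proved either.

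The estimate \eqref{stab} is conditional and logarithmic. For inverse source problems the logarithmic part of the error decays as $K$ grows \cite{CIL}, \cite{EI}. Here one may expect a similar improvement under convexity conditions, such as those of \cite{SUV}.

Our argument uses data on the whole boundary, and it needs a curve of null directions $\theta$, which does not exist in the plane. Data on a part of the surface, as in seismology, are the most important remaining case. On the other hand, a damping term is of order $|k|=O(\tau^{1/2})$ in our regime and does not enter the transport equations. We therefore expect the method to recover $\lambda,\mu,\rho$ in the presence of unknown attenuation.

\end{document}
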